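\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,tikz-cd,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\et}{\textnormal{\'et}}
\newcommand{\add}{\mathrm{sum}}
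\newcommand{\pr}{\mathrm{pr}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[A Riemann Existence Theorem for Stokes Data]{A Riemann Existence Theorem for Stokes Data via Nearby Cycles at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Stokes data of irregular connections, although defined by inequalities on sectors, are algebraic objects. On a smooth variety over an algebraically closed field of characteristic zero, we define \'etale Stokes local systems with torsion coefficients, together with their moderate growth and rapid decay complexes. Over $\C$, we prove the analogues of Riemann's existence theorem and of Artin's comparison theorem. There is no restriction on the dimension, the levels or the ramification.

It follows that an extension of $\Aut(\C)$ by $\widehat{\Z}(1)$ acts on Stokes data, compatibly with tensor products, inverse images and cohomology. As an application, we extend to wild character varieties the theorem of Esnault--Kerz on the density of quasi-unipotent monodromy.
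\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Regular singularities on a smooth complex variety $U$ can be studied in three ways. One starts with a differential system, and the Riemann--Hilbert correspondence turns it into a local system on $U(\C)$. By Riemann's existence theorem, local systems with finite or $\ell$-adic coefficients are in turn objects of the \'etale topology, and by Artin's comparison theorem this last step preserves cohomology. The third description is the source of the action of $\Aut(\C)$ on monodromy data.

For irregular singularities, the first two descriptions are well understood. The local system has to be equipped with a \emph{Stokes structure}, which records the exponential growth of its sections at infinity. We write $\St(U,\Lambda)$ for the category of Stokes local systems with coefficients in a ring $\Lambda$. The following result is due to Deligne and Malgrange for curves. In higher dimension it rests on the resolution of turning points of K.~Kedlaya and T.~Mochizuki.

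\begin{thm}[{see \cite{Mal91,Ked11,Moc11a,Moc11b,Sab13}}]\label{thm:RH}
The category of algebraic integrable connections on $U$ is equivalent to $\St(U,\C)$.
\end{thm}

A.~D'Agnolo and M.~Kashiwara \cite{DK16} extended the topological description to all holonomic $\mathcal{D}$-modules. B.~Hepler and A.~Hohl \cite{HH} then showed how to read off from it the de Rham complexes with moderate growth and rapid decay, and proved that these are dual to each other. Their complexes make sense over any field of coefficients. Thus the objects and the cohomology of the Betti theory are available with torsion coefficients, and one may ask for the third description.

It is not evident that there should be one. A Stokes structure compares the real parts of meromorphic functions on sectors, and an automorphism $\sigma$ of $\C$ respects neither real parts nor sectors. In characteristic $p$ the role of $e^\varphi$ is played by an Artin--Schreier sheaf, but in characteristic zero the affine line is simply connected. Already the existence of the dashed arrow in
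\begin{equation}\label{eq:question}
\begin{tikzcd}
\St(U,\Lambda)\arrow[dashed]{r}\arrow{d} & \St(\sigma U,\Lambda)\arrow{d}\\
\Loc(U,\Lambda)\arrow{r}{\sigma} & \Loc(\sigma U,\Lambda)
\end{tikzcd}\tag{$\star$}
\end{equation}
is a question. Here $\sigma U$ is the conjugate variety, which need not be homeomorphic to $U$.

The purpose of this article is to construct the \'etale theory. We fix a prime $\ell$ and an Artin local ring $\Lambda$ with residue field $\Fl$, for example $\Fl$ or $W(\Fl)/\ell^n$. Let $X$ be a smooth compactification of $U$ with simple normal crossing boundary $D$. For a Stokes local system $L$, we denote by $M_*(L)$ and $M_!(L)$ the direct images on $X$ of its moderate growth and rapid decay complexes. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a smooth proper variety over an algebraically closed field $k$ of characteristic zero, and let $D\subset X$ be a simple normal crossing divisor. There are a category $\St_\et(X,D;\Lambda)$ and functors
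$$M^\et_*,\ M^\et_!\colon \St_\et(X,D;\Lambda)\longrightarrow \mathrm{D}^\mathrm{b}_\mathrm{c}(X_\et,\Lambda),$$
defined by means of the six operations on constructible \'etale sheaves, with the following properties for $k=\C$.
\begin{enumerate}[(i)]
\item The equivalence between \'etale and topological local systems on $X\setminus D$ lifts to an equivalence between $\St_\et(X,D;\Lambda)$ and the category $\St(X,D;\Lambda)$ of Stokes local systems on $(X,D)$.
\item Under this equivalence, the analytifications of $M^\et_*(L)$ and $M^\et_!(L)$ are naturally isomorphic to $M_*(L)$ and $M_!(L)$.
\end{enumerate}
\end{thm}

The construction involves a single choice, independent of $X$: that of an algebra $A$ for convolution on the affine line, which we call a \emph{Kummer algebra}. It is unique up to isomorphism, and its automorphism group is $\widehat{\Z}(1)$. The answer to \eqref{eq:question} therefore takes the following form.

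\begin{thm}\label{thm:galois}
There is a group extension
$$1\longrightarrow\widehat{\Z}(1)\longrightarrow\cG\longrightarrow\Aut(\C)\longrightarrow 1,$$
depending only on $\ell$, such that every $g\in\cG$ above $\sigma$ defines, for every smooth complex variety $U$, a $\Lambda$-linear equivalence
$$g_*\colon\St(U,\Lambda)\overset{\sim}{\longrightarrow}\St(\sigma U,\Lambda).$$
These equivalences satisfy $(gg')_*=g_*g'_*$ and have the following properties.
\begin{enumerate}[(i)]
\item The diagram \eqref{eq:question} commutes.
\item If $L$ has its exponents among functions $\varphi_a$, then $g_*L$ has its exponents among the $\sigma\varphi_a$.
\item The functors $g_*$ commute with inverse images, tensor products, duals, and extension of scalars along homomorphisms $\Lambda\to\Lambda'$ inducing the identity on $\Fl$.
\item For $L\in\St(X,D;\Lambda)$, one has $M_*(g_*L)\simeq\sigma M_*(L)$ and $M_!(g_*L)\simeq\sigma M_!(L)$. In particular, $L$ and $g_*L$ have isomorphic moderate growth cohomology and isomorphic rapid decay cohomology.
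\end{enumerate}
\end{thm}

By (iii), the action extends to $\ell$-adic Stokes data and to the completed local rings of wild character varieties. This has consequences for complex connections. The next statement was proved for ordinary character varieties by H.~Esnault and M.~Kerz \cite{EK}; see Subsection~\ref{subsec:density} for the precise formulation.

\begin{cor}\label{cor:density}
Among the complex Stokes local systems on $(X,D)$ with given rank and exponents, those whose monodromy around every component of $D$ is quasi-unipotent are Zariski dense.
\end{cor}

The closest earlier work concerns unramified Stokes structures of level one on a circle. These are equivalent to constructible sheaves on $\C$ without cohomology (see \cite{Mal91,KKP08,DHMS20} and \cite[Chapter~7]{Sab13}), and such sheaves are algebraic. The resulting convolution category \cite{Kat90} underlies exponential Hodge structures \cite{KoS11} and exponential motives \cite{FJ}. However, a Stokes structure obtained from a family of such sheaves returns to itself when its exponents $\varphi$ are rotated through $e^{i\theta}\varphi$, $0\le\theta\le 2\pi$, and a general Stokes structure does not. We are not aware of an earlier algebraic description of general Stokes data, even on curves.

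Our starting point is that, with finite coefficients, this rotation has finite order. We deduce that every Stokes local system is, \emph{\'etale locally on $X$}, a direct summand of the Laplace transform of a constructible sheaf on $U\times\A^1$ (Proposition~\ref{prop:local}). These local models are glued by morphisms of moderate growth, which need not come from morphisms of sheaves. We therefore express moderate growth through ordinary nearby cycles at infinity in the new variable (Proposition~\ref{prop:nearby}). A prototype of this step is C.~Sabbah's comparison theorem for exponential twists of regular $\mathcal{D}$-modules \cite{Sab96}. Finally, the nearby fiber at infinity has to be an algebraically defined \emph{tensor} functor, and this is what the Kummer algebra achieves. The difficulty here is that convolutions of Kummer sheaves involve Jacobi sums; compare G.~Anderson's hyperadelic gamma function \cite{And89}.

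We treat Stokes local systems, which correspond to meromorphic connections. We do not construct an \'etale counterpart of the whole derived category of holonomic $\mathcal{D}$-modules.

\subsection*{Outline of the paper}
Section~\ref{sec:background} fixes our language for Stokes structures. Section~\ref{sec:borel} recalls the case of level one, in families and over a ring. In Section~\ref{sec:nearby} we compute moderate growth complexes by nearby cycles, which leads to the \'etale definitions of Section~\ref{sec:etale}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:existence}, and Theorem~\ref{thm:galois} and Corollary~\ref{cor:density} in Section~\ref{sec:galois}.

\section{Background and notation}\label{sec:background}

\subsection{Coefficients and pairs}
Local systems are free of finite rank over $\Lambda$. The ring $\Lambda$ is a filtered union of finite local subrings $\Lambda_0$ over which it is flat, and every constructible complex descends to one of them. Hence the classical comparison theorems apply: on a complex variety, constructible \'etale complexes are equivalent to algebraically constructible complexes for the analytic topology, compatibly with the six operations (\cite[Expos\'e~XVI]{SGA4}, \cite[6.1.2]{BBD82}). We use this without further mention. Note also that every automorphism of a finitely generated $\Lambda$-module has finite order.

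A \emph{pair} $(V,D)$ is a smooth variety $V$ of pure dimension $d$ with a simple normal crossing divisor $D$. We write $j\colon V^\circ=V\setminus D\hookrightarrow V$. A variety \'etale over a pair is again a pair. Over $\C$, we denote by $\varpi\colon\wt V\to V$ the real blow-up along the components of $D$.

\subsection{Exponents}
A \emph{configuration} over a variety $B$ is a closed subscheme $S\subset B\times\A^1$ which is finite \'etale over $B$. Its local sections $\varphi_a$ are called its \emph{branches}. A configuration over $V^\circ$ is \emph{good} if the functions $1/(\varphi_b-\varphi_a)$, for $a\neq b$, are integral over $\mathcal{O}_V$. If $D=\{z_1\cdots z_q=0\}$ near $x\in V$, this means that, after adjoining roots of the $z_i$,
\begin{equation}\label{eq:good}
\varphi_b-\varphi_a=v_{ba}\,z^{-m_{ab}},\qquad v_{ba}(x)\neq 0,\quad m_{ab}\in\Q_{\geq 0}^q,
\end{equation}
with $v_{ba}$ regular at $x$. We say that $S$ is \emph{separated at $x$} if all $m_{ab}$ are non-zero.

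\begin{lemma}\label{lem:mean}
Let $k=\C$, and let $f$ be a regular function on a finite \'etale cover of $V^\circ$. Assume that the difference of any two branches of $f$ is bounded near $x$ or tends to infinity at $x$. Then, on an \'etale neighborhood of $x$, there is a good configuration, separated at $x$, whose branches agree with those of $f$ up to functions integral over $\mathcal{O}_V$.
\end{lemma}
\begin{proof}
Over the strict henselization at $x$, the branches are functions on a Kummer cover, and a difference is bounded exactly when it is regular there. This defines a Galois stable equivalence relation on the branches. Replace each class by its arithmetic mean. The Galois group permutes the means. The reciprocal of the difference of two means is regular, vanishes at $x$ and is invertible outside $D$. We obtain a good configuration, which spreads out to an \'etale neighborhood.
\end{proof}

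\subsection{Stokes local systems}
It will be convenient to encode a Stokes filtration by the growth function of sections. A \emph{gauge} on a local system $L$ is an upper semicontinuous function $\nu\colon L\to\R\cup\{-\infty\}$ on its \'etale space such that $\nu(s)=-\infty$ exactly for $s=0$, and
$$\nu(s+s')\leq\max(\nu(s),\nu(s')),\qquad \nu(\lambda s)\leq\nu(s)\quad(\lambda\in\Lambda).$$
The condition $\nu<t$ defines a subsheaf $L_{<t}$. Given a decomposition $L=\bigoplus L_a$ and continuous real functions $h_a$, the \emph{split gauge with weights $h_a$} is $\nu(\sum s_a)=\max\{h_a\mid s_a\neq0\}$. Tensor products and duals of split gauges have weights $h_a+h'_b$ and $-h_a$. They do not depend on the splittings, because the gauge of $u\in L^\vee\otimes L'$ is $\sup_{s\neq 0}(\nu'(us)-\nu(s))$.

Let $(V,D)$ be a complex pair. A morphism $u\colon L\to L'$ of gauged local systems on $V^\circ$ is \emph{bounded near} a point of $V$ or $\wt V$ if an inequality $\nu'(us)\leq\nu(s)+C$ holds near that point. It is \emph{bounded} if this is the case at all points. Gauges that are given locally on a compact space and differ by locally bounded functions can be glued, up to a bounded function, by taking their maximum over a finite closed covering.

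\begin{defi}\label{def:stokes}
Let $S$ be a good configuration over $V^\circ$. A gauged local system on $V^\circ$ \emph{has exponents in $S$} if, near every point of $\wt V$, its gauge differs by a bounded function from a split gauge with weights $\re\varphi_a$.

Let $(X,D)$ be a proper pair and $U=X^\circ$. A \emph{Stokes local system} on $(X,D)$ is a gauged local system on $U$ which, \'etale locally on $X$, has exponents in a good configuration. With bounded morphisms, these form the category $\St(X,D;\Lambda)$. We let $\St(U,\Lambda)$ be the union of these categories over all $(X,D)$ compactifying $U$.
\end{defi}

Stokes local systems are clearly stable under duals and under inverse images by morphisms of pairs. Let $p\in\wt V$ lie above $x$, with angular coordinates $\alpha=(\alpha_1,\dots,\alpha_q)$. Write
\begin{equation}\label{eq:order}
b<_pa\quad\Longleftrightarrow\quad m_{ab}\neq0\ \text{ and }\ \re\big(v_{ba}(x)\,e^{-i\langle m_{ab},\alpha\rangle}\big)<0 .
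\end{equation}
Setting $m_{aa}=0$, the function $\re(\varphi_b-\varphi_a)$ is bounded above near $p$ if and only if $m_{ab}=0$ or $b<_pa$. Hence, if $L$ and $L'$ have exponents in $S$, a morphism $u$ is bounded near $p$ if and only if its components $u_{ba}\colon L_a\to L'_b$ in splittings at $p$ satisfy
\begin{equation}\label{eq:triangular}
u_{ba}\neq 0\quad\Longrightarrow\quad m_{ab}=0\ \text{ or }\ b<_pa.
\end{equation}

\begin{rem}
The subsheaves $L_{\leq\varphi}=\{\nu\leq\re\varphi+O(1)\}$ form the usual Stokes filtration. The goodness condition of \cite{Moc11b,Sab13} is slightly stronger than ours, and is reached after further blow-ups. It is no restriction that our exponents are algebraic functions. Indeed, by the Levelt--Turrittin theorem over the function field of $\{z_i=0\}$, the coefficients of the negative powers of $z_i$ in an irregular value of an algebraic connection are algebraic. The polar part is a finite combination of these coefficients and of their Taylor coefficients.
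\end{rem}

We will need three elementary lemmas.

\begin{lemma}\label{lem:summand}
If $L$ has exponents in $S$ and $e$ is a bounded idempotent of $L$, then $eL$, with the induced gauge, has exponents in $S$.
\end{lemma}
\begin{proof}
Choose a splitting at $p$ and merge the summands with $m_{ab}=0$ into blocks. By \eqref{eq:triangular}, $e$ is block triangular, so its diagonal part $e_0$ is idempotent. The endomorphism $h=ee_0+(1-e)(1-e_0)$ is unipotent triangular, hence $h$ and $h^{-1}$ are bounded near $p$. Since $he_0=eh$, it carries the splitting of $e_0L$ to a splitting of $eL$.
\end{proof}

\begin{lemma}\label{lem:open}
Let $L$ and $L'$ have exponents in $S$, and let $u\colon L\to L'$ be a morphism of local systems. The set of points of $V$ near which $u$ is bounded is Zariski open.
\end{lemma}
\begin{proof}
Its complement $Z$ is closed in the analytic topology. If $x\in Z$, then \eqref{eq:triangular} fails for some $a,b$ at some $p$ above $x$. As $m_{ab}\neq 0$, we can move $p$ slightly in the fiber so that the real part in \eqref{eq:order} is strictly positive. This persists when $x$ moves in its stratum for the normal crossing stratification. Thus $Z$ is a union of connected components of strata. Being constructible and closed, it is Zariski closed.
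\end{proof}

\begin{lemma}\label{lem:tensor}
The category $\St(U,\Lambda)$ is stable under tensor products and direct sums.
\end{lemma}
\begin{proof}
Take two objects on a common $(X,D)$. On each of finitely many \'etale $V\to X$, their tensor product or direct sum is locally split, up to bounded functions, by the branches of a function $f$ on a finite \'etale cover of $V^\circ$. The differences of these branches define a morphism $V^\circ\to\mathrm{Sym}^n\PP^1$. Let $\Gamma\to V$ be the closure of its graph.

By the flattening theorem \cite[Th\'eor\`eme~5.2.2]{RG71} and resolution of singularities, there is a modification of pairs $X'\to X$, isomorphic over $U$, such that the strict transforms $\Gamma'$ are flat over $X'$. Then $\Gamma'\to V\times_XX'$ is flat, proper and birational, hence an isomorphism. So the differences of branches have no points of indeterminacy above $X'$, and Lemma~\ref{lem:mean} applies at every point.
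\end{proof}

\subsection{Moderate growth and rapid decay}
For a gauged local system $L$ on $V^\circ$, set
$$M_*(L)=\varinjlim_{t\to+\infty}\RR j_*(L_{<t}).$$
Using Godement resolutions, this is a subcomplex of the complex computing $\RR j_*L$, and it is functorial for bounded morphisms. The module $H^0(V,M_*(L))$ consists of the sections of $L$ whose gauge is locally bounded above on $V$. For a Stokes local system on $(X,D)$, we also set
$$M_!(L)=\RR\mathcal{H}om(M_*(L^\vee),\Lambda_X).$$
Over a field, these are the direct images under $\varpi$ of the moderate growth and rapid decay objects of \cite[Definition~5.1 and Proposition~6.3]{HH}. For complex coefficients they correspond, up to a shift, to the de Rham complexes with these growth conditions \cite[Propositions~4.1 and~7.5]{HH}. Their cohomology is then algebraic de Rham cohomology and rapid decay homology \cite{Hie09}. These identifications explain the terminology, but the proofs below do not use them.

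\section{Stokes structures of level one}\label{sec:borel}

In this section, we review the equivalence between sheaves without cohomology on the line and Stokes structures of level one. It is well known over a field \cite{Mal91,KKP08,DHMS20}. We include a proof since we need it in families and over $\Lambda$ or $\Lambda_0$. The matrix identity behind it goes back to Killing and Coxeter; see \cite{Boa05}.

\begin{defi}
Let $S$ be a configuration over $B$. A \emph{Borel sheaf} over $B$, singular along $S$, is a constructible sheaf $F$ on $B\times\A^1$ with free stalks, locally constant on $S$ and on its complement, such that $\RR\Gamma(\A^1,F_y)=0$ for every closed point $y\in B$.
\end{defi}

For the rest of this section, $B$ is a complex manifold and $S$ is only assumed to be holomorphic. Let $w$ be the coordinate on $\A^1$. For $\tau\in S^1$, the sections of $F$ on the half-planes $\{\re\tau w\gg0\}$ form a local system $\Psi_\tau F$ on $B$. These assemble to a local system $\Psi_\bullet F$ on $B\times S^1$. For $s\in(\Psi_\tau F)_y$, put
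$$\nu(s)=\inf\{t\mid s\text{ extends to a section of $F_y$ on }\{\re\tau w\geq t\}\}.$$
We abbreviate $\Psi F=\Psi_1F$.

\begin{prop}\label{prop:laplace}
The functor $\Psi_\bullet$ is an equivalence from Borel sheaves singular along $S$ to local systems on $B\times S^1$ with a gauge that is locally split with weights $\re\tau\varphi_a$. Here morphisms are required not to increase the gauge.
\end{prop}
\begin{proof}
Fix $y\in B$. Choose a direction $\delta\in S^1$ which is \emph{admissible}, that is, parallel to no difference $\varphi_b-\varphi_a$. Number the branches $1,\dots,n$ by increasing $\im(\varphi_a/\delta)$.

Since $\Gamma(\C,F_y)=0$, the sheaf $F_y$ has no sections with finite support. Let $E$ be its stalk far away in the direction $\delta$. Transport along the ray $\varphi_a+\R_{\geq0}\delta$ identifies the stalk at $\varphi_a$ with a submodule $E^a\subset E$, which is fixed pointwise by the corresponding local monodromy $T_a$. Giving $F_y$ is equivalent to giving $(E,E^a,T_a)$. If $H=\C$, or if $H=\{\re\tau w\geq t\}$ with $\re\tau\delta>0$, then
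$$\RR\Gamma(H,F_y)\simeq\Big[E\longrightarrow\bigoplus_{\varphi_a\in H}E/E^a\Big].$$
So $F_y$ has no cohomology if and only if there is a decomposition $E=\bigoplus E_a$ with $E^a=\bigoplus_{b\neq a}E_b$. In this case
\begin{equation}\label{eq:halfplane}
\RR\Gamma(\{\re\tau w\geq t\},F_y)\simeq\bigoplus_{\re\tau\varphi_a<t}E_a .
\end{equation}
Thus the $E_a$ split the gauge on the half-circle $\{\re\tau\delta>0\}$. As $\delta$ varies, these half-circles cover $S^1$.

The monodromy at infinity is $T=T_1\cdots T_n$. Now $T$ agrees with $T_1$ on $E_1$, next $T_1^{-1}T$ agrees with $T_2$ on $E_2$, and so on. Hence $T$ determines the $T_a$, and a graded map commutes with all $T_a$ if and only if it commutes with $T$. Starting from an arbitrary $T\in\mathrm{GL}(E)$, this recursion produces invertible $T_a$ exactly when
\begin{equation}\label{eq:bigcell}
T(E_1\oplus\dots\oplus E_i)\oplus E_{i+1}\oplus\dots\oplus E_n=E\qquad\text{for all }i.
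\end{equation}
So Borel sheaves over $y$ are equivalent to graded modules with an automorphism satisfying \eqref{eq:bigcell}.

Next consider a locally split gauge on $S^1$. The two points with $\re\tau\delta=0$ cut the circle into two arcs. On each arc, any two weights exchange their order exactly once. The gauge is split on the whole arc. Indeed, just before a crossing point, the splitting constructed so far differs from a local splitting by a unipotent matrix. This matrix is a product of one that involves only pairs which have not yet crossed and one that involves only pairs which have. The first factor can be absorbed into the old splitting and the second into the local one.

A gauge on an arc therefore amounts to two opposite flags at its end points. The first arc gives the grading of $E$, and \eqref{eq:bigcell} says that the flags are also opposite along the second arc. We have found the same category as before.

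Finally, $\delta$ remains admissible on a small ball around $y$, and both descriptions hold unchanged over this ball. Both categories satisfy gluing on $B$, which concludes the proof.
\end{proof}

\begin{cor}\label{cor:borelstokes}
Let $F$ be a Borel sheaf over $V^\circ$, singular along a good configuration $S$. Then $\Psi F$ has exponents in $S$.
\end{cor}
\begin{proof}
By \eqref{eq:good}, the arguments of the differences $\varphi_b-\varphi_a$ extend continuously to $\wt V$. Near any point of $\wt V$, some fixed $\delta$ with $\re\delta>0$ is therefore admissible, and \eqref{eq:halfplane} gives the splitting.
\end{proof}

\section{Moderate growth and nearby cycles at infinity}\label{sec:nearby}

In this section, $k=\C$. We show that the moderate growth complex of a tensor product of gauged local systems $\Psi F_i$ is an ordinary complex of nearby cycles.

\subsection{Convolution}
For a non-empty list $\bF=(F_1,\dots,F_n)$ of Borel sheaves over $B$, we write
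$$P_\bF=F_1[1]\boxtimes_B\dots\boxtimes_BF_n[1],\qquad \Psi_\bullet\bF=\Psi_\bullet F_1\otimes\dots\otimes\Psi_\bullet F_n .$$
Let $(P_\bF)_{<t}$ be the complex on $B\times S^1\times\C^n$ obtained by restricting $P_\bF$ to the open set $\{\re\tau\sum w_i<t\}$ and extending by zero. Let $\pr$ be the projection along $\C^n$.

\begin{lemma}\label{lem:halfspace}
There are isomorphisms $\RR\pr_*(P_\bF)_{<t}\simeq(\Psi_\bullet\bF)_{<t}$. They are compatible with increasing $t$, with cup products and with base change on $B\times S^1$.
\end{lemma}
\begin{proof}
We work locally on $B\times S^1$ and first take the direct image under $\kappa\colon w\mapsto\re\tau w$ in each variable. Since $F_i$ is locally constant outside a disc, $\RR\kappa_*$ can be computed on a strip $|\im\tau w|\leq R$, on which $\kappa$ is proper. Base change and the K\"unneth and projection formulas therefore hold.

As $F_i$ has no cohomology along the fibers, the Mayer--Vietoris sequence identifies its cohomology on a line $\{\re\tau w=t_i\}$ with the sum of its cohomologies on the two closed half-planes bounded by this line. By \eqref{eq:halfplane},
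$$\RR\kappa_*F_i\simeq\bigoplus_a(E_a)_{\{t_i>\re\tau\varphi_a\}}\oplus\bigoplus_a(E'_a)_{\{t_i<\re\tau\varphi_a\}},$$
where the $E_a$ split $\Psi_\tau F_i$ and the $E'_a$ split $\Psi_{-\tau}F_i$.

Take the external product of these sheaves, cut it off to $\{\sum t_i<t\}$, and push forward along $\R^n$. A summand with a factor of the second kind contributes nothing, because $\RR\Gamma(\R,\Lambda_{(-\infty,c)})=0$. The other summands are constant with stalk $E_{a_1}\otimes\dots\otimes E_{a_n}$ on the open simplices
$$\Big\{t_i>\re\tau\varphi_{a_i}\text{ for all }i,\quad \sum t_i<t\Big\}.$$
Such a summand contributes its stalk in degree $n$ over the open set $\{\sum\re\tau\varphi_{a_i}<t\}$, and zero elsewhere. This gives the formula locally.

For large $t$, the cup product of the isomorphisms for the individual $F_i$ is an isomorphism, since it corresponds to the inclusion of an open box into an open simplex. This makes the identification canonical and compatible with cup products.
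\end{proof}

The \emph{convolution} of complexes on $B\times\A^1$ is $P*Q=\RR\add_*(P\boxtimes_BQ)$, where $\add$ is the sum of the coordinates. We set $\one=\Lambda_{\{w\neq0\}}[1]$. This is a shifted Borel sheaf whose transform is $\Lambda$ with weight $0$. It differs from the skyscraper sheaf at $0$ by a constant sheaf, so it is a unit for the convolution of complexes without cohomology along the fibers.

\begin{lemma}\label{lem:conv}
Let $F$ and $F'$ be Borel sheaves over $B$, singular along $S$ and $S'$.
\begin{enumerate}[(i)]
\item The formation of $G=(F[1]*F'[1])[-1]$ commutes with base change and with external products over $B$. The complex $G$ is a sheaf, locally constant outside $S+S'$. Each $G_y$ is a Borel sheaf, and $\Psi_\bullet G\simeq\Psi_\bullet F\otimes\Psi_\bullet F'$ with the tensor gauge.
\item There are a Borel sheaf $F^\vee$ and a morphism $\mathrm{ev}\colon F[1]*F^\vee[1]\to\one$ which identifies $\Psi_\bullet F^\vee$ with the dual of the gauged local system $\Psi_\bullet F$.
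\end{enumerate}
\end{lemma}
\begin{proof}
(i) The singular locus of $F\boxtimes_BF'$ is finite over $B\times\A^1$ under $\add$. Locally on the target, $\RR\add_*$ can thus be computed on a large closed disc in the fibers, which gives base change and the projection formula. Outside $S+S'$ this singular locus is a configuration, so $G$ is locally constant there.

By the K\"unneth formula, $\RR\Gamma(\C,G_y)=0$. Constructible sheaves on the affine line have cohomology only in degrees $0$ and $1$, so no cohomology sheaf of $G_y$ has any cohomology. By Lemma~\ref{lem:halfspace}, the generic stalk of $G_y$ is free and lies in degree $0$. A constructible sheaf without cohomology which vanishes generically is zero. Hence $G_y$ is a sheaf. Its stalks are direct summands of the generic one, as in the proof of Proposition~\ref{prop:laplace}. The last assertion is Lemma~\ref{lem:halfspace}.

(ii) Proposition~\ref{prop:laplace} provides a Borel sheaf $F^\vee$, singular along $-S$, with the dual transform. Take $F'=F^\vee$ in (i). By the same proposition applied over each point $y$, the duality pairing comes from morphisms $G_y\to\Lambda_{\{w\neq0\}}$.

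It remains to see that these depend continuously on $y$. Outside $S+S'$ they are obtained by parallel transport from infinity, so they form a morphism of sheaves there. A section of $G$ on the product of a ball in $B$ and a small disc is sent to a function which is constant on each fiber disc. We can evaluate this function at a point outside $S+S'$, so it is locally constant in $y$ as well.
\end{proof}

\subsection{Comparison with nearby cycles}
Let $(V,D)$ be a pair, and let $\pi\colon V\times\A^1\to V$ be the projection.

\begin{prop}\label{prop:nearby}
Let $\bF$ be a list of Borel sheaves over $V^\circ$, and put $K=\RR(j\times\add)_*P_\bF$. Let $\psi K$ be its complex of nearby cycles along $V\times\{\infty\}$ for the function $1/w$. Then the complexes $M_*(\Psi_\tau\bF)$ form a locally constant family over $\tau\in S^1$, and
$$M_*(\Psi\bF)\simeq\psi K[-1].$$
If $T$ is the monodromy of this family, there is a distinguished triangle
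\begin{equation}\label{eq:triangle}
\RR\pi_!K\longrightarrow M_*(\Psi\bF)\xrightarrow{\ T-1\ }M_*(\Psi\bF)\overset{+1}{\longrightarrow},
\end{equation}
whose first arrow enlarges supports from $\{|\sum w_i|\leq R\}$ to $\{\re\sum w_i<t\}$. For a single Borel sheaf $F$, the complex $M_*(\Psi F)[d]$ is perverse and of finite Tor-dimension.
\end{prop}
\begin{proof}
We have $\RR\pr_*P_\bF=0$, and hence $\RR\pi_*K=0$. By Lemma~\ref{lem:halfspace}, the complex $(\Psi_\tau\bF)_{<t}[1]$ is therefore the direct image of the restriction of $P_\bF$ to $\{\re\tau\sum w_i\geq t\}$. In the limit over $t$, closed half-spaces may be replaced by open ones. Thus
$$M_*(\Psi_\tau\bF)[1]\simeq\varinjlim_t\RR\pi_*\big(K|_{V\times\{\re\tau w>t\}}\big),$$
and the same formula holds over $V\times S^1$ with $\tau$ as a variable.

The complex $\psi K$ is given by this formula with the universal cover of $\{|w|>t\}$ in place of the half-plane. A choice of $\arg\tau$ lifts the half-plane to this cover and defines a restriction morphism $\psi K\to M_*(\Psi_\tau\bF)[1]$. By the Milnor--L\^e fibration theorem (\cite{Le77}; cf.\ \cite[\S\S8.5--8.6]{KS90}), if $\Omega$ is a sufficiently small ball around $x\in V$, the direct image of $K|_{\Omega\times\C}$ on the $w$-line is locally constant for $|w|\gg0$. As the cover and the half-plane are contractible, the restriction is an isomorphism on stalks. The same holds when $\tau$ varies in a small arc. This proves the first assertions, and it identifies $T$, for a suitable orientation of $S^1$, with the monodromy of $\psi K$.

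Since $\RR\pi_*K=0$, the complex $\RR\pi_!K[1]$ is the restriction to $V\times\{\infty\}$ of the direct image of $K$ on $V\times\PP^1$. So \eqref{eq:triangle} is the usual triangle for nearby cycles.

Finally, $F$ has no sections supported on the smooth divisor $S$, so $F[d+1]$ is perverse. The direct image under the affine open embedding $j\times\mathrm{id}$ and the functor $\psi[-1]$ preserve perversity and finite Tor-dimension.
\end{proof}

\section{\'Etale Stokes local systems}\label{sec:etale}

In this section, $k$ is any algebraically closed field of characteristic zero. The first term of \eqref{eq:triangle} and its cup products are algebraic, but it only sees the invariants of $T$. We will remove $T$ by convolving with its regular representation.

\begin{rem}\label{rem:lefschetz}
To check that the definitions below are well posed, it suffices to treat $k=\C$. Each assertion involves finitely many varieties and constructible sheaves, and these descend to an algebraically closed subfield that embeds into $\C$. In characteristic zero, the six operations and the categories of sheaves constructible for a given stratification are invariant under extension of algebraically closed fields (\cite[Expos\'e~XIII]{SGA1}, \cite[Expos\'e~XVI]{SGA4}).
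\end{rem}

\subsection{Kummer algebras}
Let $\mathcal{B}_0$ be the category of complexes $F[1]$, where $F$ is a local system on $\Gm$ extended by zero to $\A^1$. By Lemma~\ref{lem:conv}, it is symmetric monoidal under convolution, with unit $\one$. Over $\C$, the functor $\Psi_\bullet$ and the cup product give a symmetric monoidal equivalence with the category of local systems on $S^1$.

Consider commutative algebras $A_N$ in $\mathcal{B}_0$ of generic rank $N$ which are separable (the multiplication has a bimodule section) and satisfy $\mathrm{Hom}(\one,A_N)=\Lambda$. Over $\C$, such an object corresponds to a finite \'etale $\Lambda$-algebra with an automorphism. As $\Lambda$ is strictly henselian, this algebra is $\Lambda^N$, and the last condition says that the automorphism is an $N$-cycle. Hence $A_N$ exists and is unique up to isomorphism, and its automorphism group is generated by the monodromy and has order $N$. For $N\mid N'$ there is an embedding $A_N\to A_{N'}$, whose image is unique.

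\begin{defi}
A \emph{Kummer algebra} is an inductive system $A=(A_N)$ of such algebras, indexed by $N=1!,2!,3!,\dots$
\end{defi}

By the above, the isomorphisms between two Kummer algebras form a torsor under $\pi_1(\Gm)=\widehat{\Z}(1)$, and every isomorphism between their $N$-th terms extends to the whole systems. This torsor does not change under reduction from $\Lambda$ to $\Fl$.

We fix a Kummer algebra $A$. For $k=\C$, we take the one for which $\Psi_\bullet A_N$ is the direct image of $\Lambda$ under the $N$-th power map of $S^1$. Evaluation at $1$ then gives compatible algebra homomorphisms $\varepsilon\colon\Psi A_N\to\Lambda$.

\subsection{Moderate sections and morphisms}
Let $(V,D)$ be a pair, and let $\bF$ be a list of Borel sheaves over $V^\circ$. Set
$$C_N(\bF)=\RR\pi_!\,\RR(j\times\add)_*(P_\bF\boxtimes A_N)\in\mathrm{D}^\mathrm{b}_\mathrm{c}(V_\et,\Lambda).$$
The K\"unneth formula for $\RR\pi_!$, the morphism $\RR\add_!\to\RR\add_*$ and the multiplication of $A_N$ define products
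\begin{equation}\label{eq:product}
C_N(\bF)\otimes C_N(\bG)\longrightarrow C_N(\bF,\bG).
\end{equation}
For large $N$, we define
$$\Psi^\et\bF=\mathcal{H}^0C_N(\bF)|_{V^\circ},\qquad M^\et(F)=\big({}^p\mathcal{H}^dC_N(F)\big)[-d].$$
We call a section of $\Psi^\et\bF$ \emph{moderate} if it comes from $H^0(V,C_N(\bF))$. The next proposition shows that these notions stabilize in $N$, and that \eqref{eq:product} identifies $\Psi^\et\bF$ with $\bigotimes_i\Psi^\et F_i$.

\begin{prop}\label{prop:sections}
Let $k=\C$. There are morphisms $c_N\colon C_N(\bF)\to M_*(\Psi\bF)$, compatible with products and with increasing $N$. For large $N$, they induce isomorphisms
$$\Psi^\et\bF\simeq\Psi\bF,\qquad H^0(V,C_N(\bF))\simeq H^0(V,M_*(\Psi\bF)),\qquad M^\et(F)\simeq M_*(\Psi F).$$
In particular, a section is moderate if and only if its gauge is locally bounded above on $V$.
\end{prop}
\begin{proof}
Apply Proposition~\ref{prop:nearby} to the list $\bF$ extended by $A_N[-1]$. All weights of $\Psi_\bullet A_N$ are zero. The moderate growth complex of the extended list is therefore $M_*(\Psi_\tau\bF)\otimes\Psi_\tau A_N$, as a family over $S^1$. With $M=M_*(\Psi\bF)$, we obtain a distinguished triangle
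$$C_N(\bF)\longrightarrow M\otimes\Lambda^N\xrightarrow{\ T\otimes\zeta-1\ }M\otimes\Lambda^N\overset{+1}{\longrightarrow},$$
where $\zeta$ is an $N$-cycle. Let $c_N$ be the first arrow followed by $\varepsilon$. Over $\C$, the product \eqref{eq:product} is the cup product with supports followed by the multiplication of $A_N$. Enlarging supports preserves cup products, and $\varepsilon$ is multiplicative. By Lemma~\ref{lem:halfspace}, $c_N$ is thus compatible with products.

For an automorphism $T$ of an object in a $\Lambda$-linear abelian category, $\varepsilon$ identifies $\ker(T\otimes\zeta-1)$ with $\ker(T^N-1)$. We apply this to the local system $M|_{V^\circ}$, to the module $H^0(V,M)$ and, for a single $F$, to the perverse sheaf $M[d]$. In each case there is no cohomology in lower degrees, so this kernel is the corresponding cohomology object of $C_N$. In each case the endomorphisms form a finitely generated $\Lambda$-module, so $T$ has finite order. Hence $T^N=1$ for every large factorial $N$.
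\end{proof}

A morphism $\mathrm{ev}\colon F[1]*F^\vee[1]\to\one$ induces contractions $C_N(F,F^\vee,\bG)\to C_N(\bG)$, by Lemma~\ref{lem:conv}(i) and the identity $\one*A_N=A_N$. In the same way it induces a pairing $\Psi^\et F\otimes\Psi^\et F^\vee\to\Lambda$.

\begin{defi}
A \emph{dual} of $F$ is a Borel sheaf $F^\vee$ with a morphism $\mathrm{ev}$ such that this pairing is perfect and the identity, viewed as a section of $\Psi^\et(F^\vee,F)$, is moderate.

A morphism of local systems $u\colon\Psi^\et\bF\to\Psi^\et\bG$ is \emph{moderate} if the corresponding section of $\Psi^\et(\bF^\vee,\bG)$ is moderate. For single Borel sheaves, multiplication by this section and contraction give
$$C_N(F)\longrightarrow C_N(F,F^\vee,G)\longrightarrow C_N(G).$$
We denote the induced morphism by $M^\et(u)\colon M^\et(F)\to M^\et(G)$.
\end{defi}

\begin{prop}\label{prop:morphisms}
Let $k=\C$. Every Borel sheaf has a dual. A morphism $u$ is moderate if and only if it is bounded, and then $M^\et(u)=M_*(u)$.
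\end{prop}
\begin{proof}
Duals exist by Lemma~\ref{lem:conv}(ii) and Proposition~\ref{prop:sections}. For any dual, the pairing sends $(\Psi F\otimes\Psi F^\vee)_{<0}$ to $\Lambda_{<0}=0$, by Lemma~\ref{lem:halfspace}. So $\Psi F^\vee\to(\Psi F)^\vee$ does not increase the gauge. Its inverse is bounded because the identity is moderate. The gauge of $u$ as a section therefore agrees with $\sup_s(\nu(us)-\nu(s))$ up to a locally bounded function. This proves the second assertion.

The last assertion compares two morphisms of perverse sheaves, so it is local on $V$. We may thus assume that the class of $u$ is supported in $\{|\sum w_i|\leq R\}$. After enlarging supports, multiplication by this class followed by contraction and $\varepsilon$ gives a morphism of inductive systems on $V^\circ$,
$$(\Psi F\otimes\Psi A_N)_{<t}\longrightarrow(\Psi G)_{<t+R+1}.$$
A priori it lies in the derived category of inductive systems. But both sides are concentrated in degree $0$, so it is determined by its effect on sections, which is $u\otimes\varepsilon$. Applying $\RR j_*$ and passing to the limit, we find that $c_N$ intertwines $M^\et(u)$ and $M_*(u)$.
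\end{proof}

By Remark~\ref{rem:lefschetz}, it follows over any $k$ that duals exist and that the above notions do not depend on their choice. Moreover, moderate morphisms are stable under composition, and $M^\et$ is a functor.

\subsection{The \'etale category}
Let $(X,D)$ be a proper pair over $k$, and let $U=X^\circ$.

\begin{defi}\label{def:etale}
A \emph{chart} for an \'etale local system $L$ on $U$ consists of an \'etale morphism $V\to X$, a Borel sheaf $F$ over $V^\circ$ singular along a good configuration, and morphisms
$$L|_{V^\circ}\overset{\iota}{\longrightarrow}\Psi^\et F\overset{\rho}{\longrightarrow}L|_{V^\circ}\qquad\text{with }\rho\iota=\mathrm{id}.$$
An \emph{\'etale Stokes local system} is an $L$ with finitely many charts $(V_i,F_i,\iota_i,\rho_i)$ covering $X$, such that $\iota_{i'}\rho_i$ is moderate on $V_i\times_XV_{i'}$ for all $i,i'$. A morphism $L\to L'$ is a morphism $u$ of local systems such that all $\iota'_{i'}u\rho_i$ are moderate. This defines the category $\St_\et(X,D;\Lambda)$.
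\end{defi}

On $V_i$, take the image of the idempotent $M^\et(\iota_i\rho_i)$ of $M^\et(F_i)$. The morphisms $M^\et(\iota_{i'}\rho_i)$ form a descent datum on these shifted perverse sheaves. Perverse sheaves satisfy \'etale descent \cite[2.2.19]{BBD82}, so we obtain a complex $M_*^\et(L)$ on $X$, functorially in $L$. The charts $(V_i,F_i^\vee,\rho_i^\vee,\iota_i^\vee)$ make $L^\vee$ an \'etale Stokes local system, and we set
$$M^\et_!(L)=\RR\mathcal{H}om(M_*^\et(L^\vee),\Lambda_X).$$

\section{The existence theorem}\label{sec:existence}

In this section, $k=\C$. It remains to show that every Stokes local system has enough charts.

\begin{prop}\label{prop:local}
Let $L$ be a gauged local system on $V^\circ$ with exponents in a good configuration $S$ that is separated at $x\in D$. There are an \'etale neighborhood $V'$ of $x$, a Borel sheaf $F$ over $V'^\circ$ singular along $S$, and bounded morphisms $\iota\colon L\to\Psi F$ and $\rho\colon\Psi F\to L$ with $\rho\iota=\mathrm{id}$.
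\end{prop}

\subsection{Rotating the exponents}
Let $\TT=\varpi^{-1}(x)=(\R/2\pi\Z)^q$. The branches of $S$ form a finite covering of $\TT$. We order them at $(\alpha,\theta)\in\TT\times\R$ by applying \eqref{eq:order} to the exponents $e^{i\theta}\varphi_a$:
$$b<a\quad\Longleftrightarrow\quad\re\big(v_{ba}(x)\,e^{i(\theta-\langle m_{ab},\alpha\rangle)}\big)<0 .$$
A \emph{Stokes filtration} for such a family of orders is a maximal atlas of local gradings $L=\bigoplus L_a$ with triangular transition maps. Since the inequalities are open, it is determined by the submodules $\bigoplus_{b\leq a}L_b$ at all points. These are locally constant along any subset on which the order is locally constant. By \eqref{eq:triangular}, the gauge of $L$ defines a Stokes filtration on $\TT\times\{0\}$.

The next lemma is a case of the isomonodromic deformation of Stokes structures; see \cite[Chapter~4]{Moc11a} for complex coefficients. The proof is the usual induction on levels (cf.\ \cite{Sab13,PT}), and it works over $\Lambda_0$ as well as over $\Lambda$.

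\begin{lemma}\label{lem:rotation}
For every $\theta_0$, a Stokes filtration on $\TT\times\{\theta_0\}$ extends uniquely to a Stokes filtration of the inverse image local system on $\TT\times\R$.
\end{lemma}
\begin{proof}
By uniqueness, we may replace $\TT$ by its universal cover $\R^q$. We argue by induction on the number of branches, the case of one branch being trivial.

For three distinct branches, the three cyclic differences add up to zero. Comparing their leading terms for a generic positive weight on $z_1,\dots,z_q$, we see that two of $m_{ab},m_{bc},m_{ca}$ are equal. The third is then at most their common value, componentwise. It follows that there is a largest element $m\neq0$ among all $m_{ab}$. Fix a branch $a_0$, and let $c_a$ be the value of $z^m(\varphi_a-\varphi_{a_0})$ at $x$. The fibers of $a\mapsto c_a$ divide the branches into at least two classes. For $a,b$ in different classes,
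\begin{equation}\label{eq:coarse}
b<a\quad\Longleftrightarrow\quad\re\big((c_b-c_a)\,e^{i(\theta-\langle m,\alpha\rangle)}\big)<0 .
\end{equation}
This depends only on the classes. So a matrix is triangular for the branches if and only if it is block triangular for the classes and its diagonal blocks are triangular. A Stokes filtration is therefore the same as a Stokes filtration indexed by the classes, together with a Stokes filtration of each of its graded local systems indexed by the branches in that class.

Choose $\xi\in\R^q$ with $\langle m,\xi\rangle=1$. The order \eqref{eq:coarse} is constant along the lines of direction $(\xi,1)$, and each of these lines meets $\{\theta=\theta_0\}$ exactly once. Hence the filtration indexed by the classes extends uniquely. The induction hypothesis applies to its graded local systems.
\end{proof}

\subsection{Construction of the charts}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
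(a) We first show that the rotation is periodic. Since $\TT$ is compact, the local system $L$ on $V^\circ$ and its Stokes filtration on $\TT$ descend to a finite subring $\Lambda_0$. We write $L_0$ for the descended local system.

The set of all Stokes filtrations of $L_0$ on $\TT\times\{0\}$ is finite. Indeed, $\TT$ is a finite union of cells on which the order is constant, and on each cell there are only finitely many possibilities. The orders at $\theta=0$ and $\theta=2\pi$ coincide, so Lemma~\ref{lem:rotation} defines a permutation of this finite set. Let $N$ be its order. By uniqueness, the extension of our Stokes filtration to $\TT\times\R$ descends to the compact space $\TT\times(\R/2\pi N\Z)$.

(b) We next construct $F$ analytically. Cover this compact space by finitely many open sets carrying gradings, and shrink them slightly. The inequalities $b<a$ required by the non-zero entries of the transition maps then hold on the closures of the overlaps. By \eqref{eq:good} and compactness, there is a polydisc $\Delta$ around $x$ such that the inequalities $\re e^{i\theta}(\varphi_b-\varphi_a)<0$ hold on the corresponding parts of $\Delta^\circ\times(\R/2\pi N\Z)$. The split gauges with weights $\re e^{i\theta}\varphi_a$ therefore agree exactly on the overlaps. They define a gauge $\nu_\theta$ on the inverse image of $L_0$. After extension of scalars, $\nu_0$ differs from the given gauge by a bounded function near $x$.

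Take the direct image under $\R/2\pi N\Z\to S^1$, $\theta\mapsto e^{i\theta}$. By Proposition~\ref{prop:laplace}, it is $\Psi_\bullet F_0$ for a Borel sheaf $F_0$ of $\Lambda_0$-modules over $\Delta^\circ$. At $\tau=1$ we have
$$\Psi F_0\simeq\bigoplus_{n=0}^{N-1}(L_0,\nu_{2\pi n}).$$
The inclusion of the summand $n=0$ and the projection onto it are bounded near $x$.

(c) Finally, we algebraize $F_0$. For $y\in V^\circ$, let $H_y$ be the set of isomorphism classes of pairs $(G,\beta)$, where $G$ is a Borel sheaf of $\Lambda_0$-modules on $\C$ singular along $S_y$, and $\beta\colon\Psi G\to(L_0)_y^{\oplus N}$ is an isomorphism of modules. By the description in the proof of Proposition~\ref{prop:laplace}, this set is finite and varies locally trivially with $y$, and the pairs have no non-trivial automorphisms. So the $H_y$ form a finite covering space $H\to V^\circ$, which carries a universal pair.

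By the classical Riemann existence theorem, $H$ is a finite \'etale cover of $V^\circ$. The universal sheaf has finite stalks and is constructible for an algebraic stratification of $H\times\A^1$, so it is algebraic as well. Let $F$ be its extension of scalars to $\Lambda$. The universal $\beta$ and the first summand of $L^{\oplus N}$ define $\iota$ and $\rho$ on all of $H$.

Part (b) provides a section of $H$ over $\Delta^\circ$. In the normalization $\overline H$ of $V$ in $H$, the closure of this section over $\Delta$ is an open subset mapping isomorphically to $\Delta$. Hence $\overline H\to V$ is \'etale at the corresponding point $x'$ above $x$. Let $V'$ be the \'etale locus of $\overline H\to V$. By Corollary~\ref{cor:borelstokes}, both $L$ and $\Psi F$ have exponents in $S$ on $V'$. The morphisms $\iota$ and $\rho$ are bounded near $x'$. By Lemma~\ref{lem:open}, they are bounded after we shrink $V'$ to a Zariski neighborhood of $x'$.
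\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be an \'etale Stokes local system. We identify $\Psi^\et F_i$ with $\Psi F_i$ by Proposition~\ref{prop:sections}. By Proposition~\ref{prop:morphisms}, the morphisms $\iota_{i'}\rho_i$ are bounded. So the gauges $\nu\circ\iota_i$ differ by locally bounded functions and glue to a gauge on $L$, for which all $\iota_i$ and $\rho_i$ are bounded. By Corollary~\ref{cor:borelstokes} and Lemma~\ref{lem:summand}, the result is a Stokes local system. A morphism $u$ is bounded if and only if all $\iota'_{i'}u\rho_i$ are bounded, that is, moderate. We obtain a fully faithful functor
$$\St_\et(X,D;\Lambda)\longrightarrow\St(X,D;\Lambda).$$

Conversely, let $L$ be a Stokes local system. Lemma~\ref{lem:mean} and Proposition~\ref{prop:local} give a chart with bounded $\iota$ and $\rho$ at every point of $D$. Over $U$, we can use the Borel sheaf $L\boxtimes\Lambda_{\{w\neq0\}}$. Finitely many of these charts cover $X$, and the morphisms $\iota_{i'}\rho_i$ are bounded, hence moderate. This proves (i).

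On $V_i$, the complex $M_*(L)$ is the image of the idempotent $M_*(\iota_i\rho_i)$ of $M_*(\Psi F_i)$. In particular it is a shifted perverse sheaf of finite Tor-dimension. By Propositions~\ref{prop:sections} and~\ref{prop:morphisms}, it is given by the same descent datum as $M^\et_*(L)$. The dual charts define the dual gauge, so the assertion for $M_!$ follows by duality. This proves (ii).
\end{proof}

\section{The Galois action on Stokes data}\label{sec:galois}

\subsection{Conjugation}
An automorphism $\sigma$ of $\C$ carries \'etale sheaves on a variety $Y$ to \'etale sheaves on $\sigma Y$, compatibly with the six operations. In particular, $\sigma A$ is again a Kummer algebra. Let $\cG$ be the group of pairs $(\sigma,\gamma)$, where $\gamma\colon\sigma A\to A$ is an isomorphism, with the product
$$(\sigma,\gamma)(\sigma',\gamma')=(\sigma\sigma',\gamma\circ\sigma(\gamma')).$$
By Section~\ref{sec:etale}, it is an extension of $\Aut(\C)$ by $\widehat{\Z}(1)$ and depends only on $\ell$.

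\begin{proof}[Proof of Theorem~\ref{thm:galois}]
Let $g=(\sigma,\gamma)$. Then $\gamma$ gives isomorphisms $\sigma C_N(\bF)\simeq C_N(\sigma\bF)$, compatible with products and contractions. So it gives isomorphisms $\sigma\Psi^\et\bF\simeq\Psi^\et\sigma\bF$ and $\sigma M^\et(F)\simeq M^\et(\sigma F)$, and it preserves moderate morphisms and their action on $M^\et$. Goodness of a configuration is an algebraic condition. Hence $g$ carries an \'etale Stokes local system $L$ on $(X,D)$ to one on $(\sigma X,\sigma D)$ with underlying local system $\sigma L$.

By Theorem~\ref{thm:main}, we obtain equivalences
$$g_*\colon\St(X,D;\Lambda)\longrightarrow\St(\sigma X,\sigma D;\Lambda).$$
They are compatible with the group law and satisfy (i) and (iv). The functor $\Psi^\et$ commutes with base change and with extension of scalars, so these operations take charts to charts. Therefore $g_*$ commutes with them. In particular, $g_*$ does not depend on the compactification and is defined on $\St(U,\Lambda)$.

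For (ii), suppose that $L$ has exponents in $S$ on some \'etale $V\to X$. At each point of $V$, we have constructed a chart whose singular branches agree with branches of $S$ up to integral functions. This property is preserved by $\sigma$. By Corollary~\ref{cor:borelstokes} and Lemma~\ref{lem:summand}, $g_*L$ has exponents in $\sigma S$.

It remains to treat tensor products and duals. By Lemma~\ref{lem:tensor}, we may assume that $L$, $L'$ and $L\otimes L'$ are Stokes local systems on the same pair. Let $F$, $F'$ and $F''$ be the Borel sheaves of charts for them. The identity of $L\otimes L'$ induces morphisms
$$\Psi^\et(F,F')\longrightarrow\Psi^\et F''\qquad\text{and}\qquad\Psi^\et F''\longrightarrow\Psi^\et(F,F').$$
They are bounded, hence moderate, and so are their conjugates. Thus the identity of $\sigma L\otimes\sigma L'$ is bounded in both directions between $g_*L\otimes g_*L'$ and $g_*(L\otimes L')$. Compatibility with duals holds because $g$ takes dual charts to dual charts.
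\end{proof}

\subsection{Wild character varieties}\label{subsec:density}
Fix a connected proper pair $(X,D)$, a point $x_0\in U$, a rank $r$, and good configurations $S_i$ on a finite \'etale cover $(V_i)$ of $X$. Consider the Stokes local systems of rank $r$ with exponents in the $S_i$, together with a basis at $x_0$. They are represented by a scheme $\cR$ of finite type over $\Z$, the \emph{framed wild character variety} (cf.\ \cite{PT}). Concretely, choose a triangulation of $\varpi^{-1}(D)$ adapted to the orders \eqref{eq:order}. A point of $\cR$ is then a representation of $\pi_1(U,x_0)$ with a split filtration on each simplex, subject to closed compatibility conditions along the faces. By Theorem~\ref{thm:RH}, the complex points of $\cR$ are framed algebraic connections.

Put $W=W(\Fl)$, and let $\cR^\sigma$ be the scheme attached to the conjugate data. Theorem~\ref{thm:galois} gives bijections $\cR(\Lambda)\simeq\cR^\sigma(\Lambda)$, functorial in $\Lambda$. This yields the following statement.

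\begin{cor}\label{cor:local}
Every $g\in\cG$ above $\sigma$ induces a bijection $\cR(\Fl)\simeq\cR^\sigma(\Fl)$ and isomorphisms between the completed local rings of $\cR_W$ and $\cR^\sigma_W$ at corresponding points.
\end{cor}

Let $\lambda_1,\dots,\lambda_s$ be loops around the components of $D$. Corollary~\ref{cor:density} asserts that the points of $\cR(\C)$ at which all $\lambda_i$ act quasi-unipotently are Zariski dense. This is a condition on the actual monodromy, to which the Stokes matrices contribute. With Corollary~\ref{cor:local} at hand, we can follow the strategy of \cite{EK}.

\begin{proof}[Proof of Corollary~\ref{cor:density}]
Let $Y$ be an irreducible component of $\cR_{\overline\Q}$. The characteristic polynomials of the $\lambda_i$ define a morphism $Y\to\Gm^{rs}/\mathfrak{S}_r^s$. Let $Z\subset\Gm^{rs}$ be the inverse image of the closure of its image. It suffices to show that torsion points are dense in $Z$, because the image of any dense open subset of $Y$ contains a dense open subset of that closure.

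For large $\ell$, the component $Y$ is defined over $W[1/\ell]$, and there is a point $z\in\cR(\Fl)$ at which the closure of $Y$ is smooth over $W$ and which lies on no other component of $\cR_W$. The set $\mathcal{D}_z$ of points of $\cR(W)$ reducing to $z$ is then a Zariski dense subset of $Y$.

Represent $z$ by an \'etale Stokes local system, and fix $N$ large enough for all its charts. The components of $D$, the point $x_0$, the $(V_i,S_i)$, the algebra $A_N$, and this framed local system with its charts all descend to a finitely generated field $k_0\subset\C$. For $\sigma\in\Aut(\C/k_0)$, extend the descent isomorphism $\sigma A_N\simeq A_N$ to an isomorphism $\gamma\colon\sigma A\to A$. Then $g=(\sigma,\gamma)$ fixes $z$, so it acts on $\mathcal{D}_z$ by Corollary~\ref{cor:local}.

By Theorem~\ref{thm:galois}(i), $g$ acts on the underlying local systems in the classical way. Up to conjugacy, and up to replacing $g$ by its inverse, it therefore raises the monodromy along each $\lambda_i$ to the power $\chi(\sigma)$, where $\chi$ is the cyclotomic character (see \cite[\S2]{EK}). The eigenvalues at points of $\mathcal{D}_z$ are products of principal units and $e$-th roots of unity, for a fixed $e$ prime to $\ell$. The image of $\chi$ in $(\Z/e)^\times\times\Z_\ell^\times$ is open, so it contains the image of an integer $n>1$. Since $\mathcal{D}_z$ is dense, the $n$-th power map sends $Z$ into $Z$.

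The components of $Z$ are permuted transitively by $\mathfrak{S}_r^s$, so they have the same dimension. The $n$-th power map is finite, so it sends components onto components, and one of its iterates preserves some component. In characteristic zero, an irreducible subvariety of a torus that is stable under a power map of exponent at least $2$ is a torsion translate of a subtorus \cite[Lemme~10]{Hin88}. Hence every component of $Z$ is of this form, and torsion points are dense in $Z$.
\end{proof}

\end{document}
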